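\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{const}[subsection]{Construction}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
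\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\ol}{\overline}
\newcommand{\id}{\mathrm{id}}
\newcommand{\colim}{\mathop{\mathrm{colim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SmlSm}{\mathrm{SmlSm}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\logSH}{\mathrm{logSH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\cCAlg}{\mathrm{cCAlg}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\Grp}{\mathrm{Grp}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\AN}{\mathrm{AN}}
\newcommand{\mot}{\mathrm{mot}}
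\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Kth}{\mathrm{K}}
\newcommand{\Sna}{\mathrm{Sna}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\MZ}{\mathbf{M}\mathbb{Z}}
\newcommand{\Mfg}{\mathcal{M}_{\mathrm{FG}}}
\newcommand{\Msp}{\mathcal{M}_{\mathrm{FG}}^{\mathrm{sp}}}
\newcommand{\Gmlog}{\mathbb{G}_m^{\log}}

\begin{document}
\title{Motives over $\F_1$ and the Adams--Novikov spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the K-theory, the mixed motives, and the motivic cohomology of $\F_1$ in the stable motivic homotopy category of toric monoid schemes. The K-theory is the sphere spectrum, the mixed motives are the even $\MU_*\MU$-comodules, and the motivic spectral sequence is the Adams--Novikov spectral sequence. We describe the motivic sphere using the moduli stack of spectral formal groups, and we show that the logarithmic theory has the same sphere. As an application, the unit $\Sph\to\Kth(\Z)$ lifts to a multiplicative map from the Adams--Novikov filtration to the motivic filtration.
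\end{abstract}
\maketitle

\section{Introduction}

The Barratt--Priddy--Quillen theorem is often read as saying that the K-theory of the field with one element is the sphere spectrum $\Sph$, see \cite{Manin}. The K-theory of an actual field is assembled from motivic cohomology, which should compute the extensions of Tate motives. One may therefore ask for an abelian category of mixed motives over $\F_1$ whose Ext groups converge to the stable homotopy groups of spheres, compatibly with base change to $\Z$. See \cite{Soule} for a speculation of this kind on the image of $J$. The purpose of this paper is to show that the Morel--Voevodsky construction, applied to toric varieties, produces such a theory.

\subsection{Motivic homotopy theory over \texorpdfstring{$\F_1$}{F1}}

Let $\Sm/\F_1$ be the category of smooth toric monoid schemes. Following Arndt \cite[\S 4.4]{Arndt} and Park \cite[Definition 2.1]{Park}, let $\SH_{S^1}(\F_1)$ be the $\infty$-category of $\A^1$-invariant Zariski sheaves of spectra on $\Sm/\F_1$, and let $\SH(\F_1)$ be obtained from it by formally inverting $\P^1$. Park introduced the logarithmic version $\logSH(\F_1)$. He used logarithmic geometry over $\F_1$ to extend cohomology theories to log schemes and to construct the log cyclotomic trace.

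The conjectures about schemes in \cite{Park} have since been settled by the equivalence $\mathrm{MS}(S)\simeq\logSH(S)$ of \cite{Park2}, which builds on \cite{Chen}. To our knowledge, the questions about $\F_1$ itself \cite[Remarks 2.2, 2.10, 2.24]{Park} have remained open. They ask whether $\P^1$ is a symmetric object, and how to compute the stable homotopy groups and the K-theory of $\F_1$. We will see that $\P^1$ is not symmetric, so the usual method of sequential spectra does not apply.

\subsection{K-theory}

The K-theory spectrum over $\F_1$ is defined by Snaith's formula
\[
\KGL:=\Sigma^\infty\P^\infty_+[\beta^{-1}],
\qquad
\Kth^\Sna(X):=\hom(\Sigma^\infty X_+,\KGL).
\]
Its base change to a scheme is the usual $\KGL$ by \cite{GS} and \cite{SO}. Finite sets play no role in this definition. Nevertheless, we have the following result.

\begin{thmalpha}[See Theorem \ref{snaith}]
\label{thmA}
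There is a symmetric monoidal equivalence $\Mod_{\KGL}(\SH(\F_1))\simeq\Sp$. In particular,
\[
\Kth^\Sna(\F_1)\simeq\Sph.
\]
More generally, $\Kth^\Sna$ is the Zariski sheafification of $X\mapsto\Sph[\rB\cO^\times(X)]$.
\end{thmalpha}

\subsection{Mixed motives and the motivic spectral sequence}

The \emph{motivic t-structure} on $\SH(\F_1)$ is the one generated by the Tate twists $\unit(q)$ for $q\in\Z$. We call the objects of its heart \emph{mixed motives over $\F_1$}, and we set
\[
\MZ:=\tau^\mot_{\leq0}\unit,
\qquad
H^p(X,\Z(q)):=[\Sigma^\infty X_+,\Sigma^p\MZ(q)].
\]
Let $\Mfg$ be the moduli stack of one-dimensional commutative formal groups, and let $\omega$ be the line bundle of invariant differentials.

\begin{thmalpha}[See Theorem \ref{mixed}]
\label{thmB}
The symmetric monoidal abelian category of mixed motives over $\F_1$ is equivalent to that of quasi-coherent sheaves on $\Mfg$, i.e., of even $\MU_*\MU$-comodules. The equivalence sends $\MZ(q)$ to $\omega^q$, and
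\[
H^p(\F_1,\Z(q))\cong\Ext^{p,2q}_{\MU_*\MU}(\MU_*,\MU_*).
\]
\end{thmalpha}

For example, $H^1(\F_1,\Z(q))$ is cyclic of order $2$, $12$, and $240$ for $q=1$, $2$, and $4$. Consider the \emph{Adams--Novikov filtration}
\[
\Fil^n_\AN\Sph:=\Tot\tau_{\geq2n}(\MU^{\otimes\bullet+1}),
\]
which is the even filtration of \cite{HRW}. Its spectral sequence is the Adams--Novikov spectral sequence from the $E_2$-page on.

\begin{thmalpha}[See Theorem \ref{ahss}]
\label{thmC}
The filtration $\tau^\mot_{\geq2n}\KGL$ has graded pieces $\Sigma^{2n}\MZ(n)$, and it induces the Adams--Novikov filtration on $\Kth^\Sna(\F_1)\simeq\Sph$. Hence the motivic spectral sequence
\[
H^p(\F_1,\Z(q))\Longrightarrow\pi_{2q-p}\Kth^\Sna(\F_1)
\]
is the Adams--Novikov spectral sequence.
\end{thmalpha}

These results are integral and involve no completion. Note that $\MZ$ is defined by a t-structure; we make no claim about slices over $\F_1$.

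\subsection{Base change to \texorpdfstring{$\Z$}{Z}}

The motivic cohomology of $\F_1$ maps to that of $\Z$. This gives a result about ordinary algebraic K-theory.

\begin{thmalpha}[See Theorem \ref{basechange}]
\label{thmD}
The unit $\Sph\to\Kth(\Z)$ lifts canonically to a morphism of filtered $\E_\infty$-rings
\[
\Fil^\bullet_\AN\Sph\to\Fil^\bullet_\mot\Kth(\Z).
\]
In particular, there is a multiplicative morphism from the Adams--Novikov spectral sequence to the motivic spectral sequence of $\Z$, beginning with a ring map $\Ext^{p,2q}_{\MU_*\MU}(\MU_*,\MU_*)\to H^p(\Z,\Z(q))$.
\end{thmalpha}

Thus the motivically filtered K-theory of a smooth scheme over $\Z$ or over a field is a commutative algebra in even synthetic spectra \cite{Pst}.

\subsection{The motivic sphere}

Let $\Msp$ be the moduli stack of one-dimensional formal groups over connective $\E_\infty$-rings in the sense of Lurie \cite{Ell}. Let $\eta\in\pi_{1,1}\unit$ and $\rho\in\pi_{-1,-1}\unit$ be induced by the multiplication and the diagonal of $\G_m$.

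\begin{thmalpha}[See Theorems \ref{morel}, \ref{periodic}, and \ref{completion}]
\label{thmE}
The following hold in $\SH(\F_1)$.
\begin{enumerate}
\item[\textup{(1)}] We have $\pi_{p,q}\unit=0$ for $p<q$, and
\[
\bigoplus_q\pi_{q,q}\unit\cong\Z[\eta,\rho]/\big(\eta(2+\eta\rho),\rho(2+\eta\rho)\big).
\]
\item[\textup{(2)}] We have $\SH(\F_1)[\eta^{-1}]\simeq\Sp\simeq\SH(\F_1)[\rho^{-1}]$.
\item[\textup{(3)}] We have $\pi_{p,q}(\unit^\wedge_\eta)\cong\pi_{p-2q}\Gamma(\Msp,\omega^q)$.
\end{enumerate}
\end{thmalpha}

Part (1) is the analog of Morel's theorem \cite{Morel}, and the $\rho$-periodic half of (2) is the analog of Bachmann's theorem \cite{Breal}. The next result transfers our computations to the logarithmic setting.

\begin{thmalpha}[See Theorem \ref{log}]
\label{thmF}
The functor $\omega^*\colon\SH(\F_1)\to\logSH(\F_1)$ is fully faithful and symmetric monoidal. Hence the two categories have the same stable homotopy groups of spheres. The logarithmic Snaith spectrum represents $X\mapsto\Kth^\Sna(X-\partial X)$.
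\end{thmalpha}

\subsection{Method and earlier work}

We show that $\SH(\F_1)$ is freely generated by a \emph{circle}, i.e., a strictly commutative group object whose reduced part is invertible. Circles have Cartier duals. Hence $\SH(\F_1)$ has an involution, and this involution exchanges K-theory with Betti realization. Moreover, the classifying object of a circle with a coordinate is a formal group. This gives a commutative algebra $P\in\SH(\F_1)$ that plays the role of periodic algebraic cobordism. The main difficulty is to prove descent along $P$. Grassmannians are not toric, so the usual cell structure on algebraic cobordism is unavailable. We replace it by Jacobi's formula for Schur polynomials, applied in a noncommutative cohomology ring.

Building motivic homotopy theory from an abstract group object is the idea of \cite{Arndt}. The proof of Theorem \ref{thmA} is modeled on Lurie's interpretation of Snaith's theorem \cite[\S 6.5]{Ell}. Passages between formal groups and circles appear in \cite{Ell}, \cite{Mou}, and \cite{Pet}. The relations in Theorem \ref{thmE}(1) are a graded form of those of Tate and Oort \cite{TO}, and the description of $\rho$ as a diagonal is due to Dugger and Isaksen \cite{DI}. The Chow t-structure is that of Bachmann, Kong, Wang, and Xu \cite{BKWX}.

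Over $\C$, the relation of the motivic \emph{sphere} to the Adams--Novikov spectral sequence and to comodules is well established, see \cite{Levine}, \cite{GWX}, \cite{Pst}, and \cite{Greg}. Hahn, Raksit, and Wilson \cite{HRW} showed that the even filtration recovers the motivic filtrations on THH and TC. Theorems \ref{thmC} and \ref{thmD} concern K-theory itself.

\subsection*{Notation and conventions}

We refer to \cite[Appendices B, C]{Park} for monoid schemes and log monoid schemes. A \emph{tensor category} is a presentably symmetric monoidal stable $\infty$-category, and a \emph{tensor functor} $F$ is a colimit preserving symmetric monoidal functor. Its right adjoint is $F_*$. For a commutative algebra $A$ in a tensor category $\cD$, a tensor functor out of $\Mod_A(\cD)$ is the same as a tensor functor $F$ out of $\cD$ with an algebra map $F(A)\to\unit$ \cite[\S 4.8.5]{HA}.

\medskip
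\begin{tabular}{l|l}
$\cC$ & $\SH(\F_1)$\\
$\Lambda$ & category of finitely generated free abelian groups, with $\oplus$\\
$\G$, $T$ & reduced suspension spectra of $\G_m$ and $\P^1$, so $T\simeq\Sigma\G$\\
$\Hom$, $\hom$, $[-,-]$ & hom space, hom spectrum, and their $\pi_0$\\
$\Gamma(E)$, $E^\vee$ & $\hom(\unit,E)$ and the dual of $E$\\
$E(q)$, $\pi_{p,q}E$ & $\Sigma^{-q}\G^q\otimes E$ and $[\Sigma^p\unit(q),E]$\\
$\CAlg$, $\cCAlg$ & commutative algebras and cocommutative coalgebras\\
$\Ab(\cX)$ & finite product preserving functors $\Lambda\to\cX$
\end{tabular}

\section{Circles and Cartier duality}

In this section, we characterize $\SH(\F_1)$ by a universal property, and we use it to compute the lowest homotopy groups of the sphere. We identify $\Lambda$ with the full subcategory of tori in $\Sm/\F_1$ by $N\mapsto\Spec(\F_1[N^\vee])$.

\begin{prop}
\label{tori}
Restriction gives a symmetric monoidal equivalence
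\[
\SH_{S^1}(\F_1)\simeq\PSh(\Lambda,\Sp),
\]
where the target has the objectwise tensor product.
\end{prop}
\begin{proof}
An affine monoid scheme has a unique closed point, so each of its Zariski coverings contains the identity. Hence evaluation at an affine object preserves colimits of sheaves. Every object is a finite colimit of its affine open subschemes. It follows that Zariski sheaves are the same as presheaves on the affine objects $\A^r\times\G_m^s$.

Maps of pointed monoids preserve units, so $u(\A^r\times\G_m^s):=\G_m^s$ defines a left adjoint of the inclusion of $\Lambda$ into the affine objects. It preserves finite products. To conclude, observe that the $\A^1$-invariant presheaves are exactly those pulled back along $u$.
\end{proof}

\begin{cor}
\label{notsym}
The cyclic permutation of $T^{\otimes3}$ in $\SH_{S^1}(\F_1)$ is not homotopic to the identity, i.e., $\P^1$ is not a symmetric object.
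\end{cor}
\begin{proof}
The group $\pi_3$ of the value of $T^{\otimes3}$ at $\Z\in\Lambda$ is free on the set $(\Z-0)^3$, and the permutation acts nontrivially on this set.
\end{proof}

\begin{df}
Let $\cD$ be a tensor category. For a symmetric monoidal functor $H\colon\Lambda\to\cD$, the maps $0\to\Z\to0$ give a splitting $H(\Z)\simeq\unit\oplus\ol H$. We call $H$ a \emph{circle} if $\ol H$ is invertible.
\end{df}

Since $\oplus$ is the product in $\Lambda$, a symmetric monoidal functor $\Lambda\to\cD$ is the same as an object of $\Ab(\cCAlg(\cD))$. Since $\oplus$ is also the coproduct, each $H(N)$ is a commutative algebra. A morphism of circles is an isomorphism if it is so on $\ol H$.

\begin{thm}
\label{universal}
For a tensor category $\cD$, the space of tensor functors $\cC\to\cD$ is the space of circles in $\cD$. The objects $\G^n$ for $n\in\Z$ are compact generators of $\cC$.
\end{thm}
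\begin{proof}
The first claim follows from Proposition \ref{tori} and the universal properties of presheaves \cite[\S 4.8.1]{HA} and of formal inversion \cite[Proposition 2.9]{Robalo}.

Let $\cC_0$ be the thick subcategory generated by the $\G^n$, and consider the tensor functor $r\colon\mathrm{Ind}(\cC_0)\to\cC$. The universal circle takes values in $\cC_0$, so it yields a tensor functor $s$ with $rs\simeq\id$. Since $s$ sends $\cC_0$ into $\cC_0$, where $r$ is the inclusion, we have $sr\simeq\id$ on $\cC_0$ and hence everywhere.
\end{proof}

\begin{const}
\label{cartier}
The values of a circle $H$ are dualizable. Its \emph{Cartier dual} is the circle $H^\vee(N):=H(N^\vee)^\vee$. This operation is an involution and is natural in $\cD$. By Theorem \ref{universal}, it defines a symmetric monoidal equivalence
\[
\D\colon\cC\to\cC,\qquad\D^2\simeq\id,\qquad\D(\G)\simeq\G^{-1},\qquad\D(T)\simeq\unit(-1).
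\]
Note that $\D$ is covariant. In particular, $\pi_{p,q}\unit\cong\pi_{p-2q,-q}\unit$.
\end{const}

\begin{const}
Recall that $\Ab$ of the $\infty$-category of spaces is $\rD(\Z)_{\geq0}$. The functor $X\mapsto X\otimes\unit$ from spaces to $\cCAlg(\cD)$ and its right adjoint $\Hom(\unit,-)$ preserve finite products. They therefore induce adjoint functors $Z\mapsto\unit[Z]$ and $H\mapsto\pt(H)$ on abelian group objects:
\begin{equation}
\label{points}
\Hom(\unit[Z],H)\simeq\Hom_{\rD(\Z)}(Z,\pt(H)).
\end{equation}
If $H$ is a circle, then the underlying space of $\pt(H)$ is $\Hom_{\CAlg(\cD)}(H(\Z)^\vee,\unit)$.

Both $\unit[\Z/2]$ and $\unit[\Sigma\Z]$ are circles. We call the latter the \emph{topological circle}. The topological circle in $\Sp$ is classified by the \emph{Betti realization} $b\colon\cC\to\Sp$.
\end{const}

\begin{const}
\label{relations}
The multiplication and the comultiplication of $\Sigma^\infty\G_{m+}\simeq\unit\oplus\G$ have components $\G^2\to\G$ and $\G\to\G^2$. They define $\eta\in\pi_{1,1}\unit$ and $\rho\in\pi_{-1,-1}\unit$, which are exchanged by $\D$. Let $\epsilon,\sigma\in\pi_{0,0}\unit$ be given by the symmetry of $\G\otimes\G$ and the antipode.

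Commutativity and cocommutativity give $\epsilon\eta=\eta$ and $\epsilon\rho=\rho$. Reordering tensor powers of $\G$ only introduces powers of $\epsilon$ \cite{Dugger}, so it has no effect on terms containing $\eta$ or $\rho$. In particular, $\eta$ and $\rho$ commute. With $v:=\eta\rho$, the bialgebra axiom on the component $\G^2\to\G^2$ and the antipode axioms read
\[
v=1+\epsilon+4v+v^2,\qquad1+\sigma+\sigma v=0,\qquad\sigma^2=1.
\]
The last two give $\sigma=-1-v$ and $v^2=-2v$. Hence
\begin{equation}
\label{eps}
\epsilon=\sigma=-1-\eta\rho,\qquad\eta(2+\eta\rho)=0,\qquad\rho(2+\eta\rho)=0.
\end{equation}
\end{const}

\begin{thm}
\label{morel}
The spectra $\Gamma(\G^n)$ are connective for all $n\in\Z$, and
\[
\bigoplus_n\pi_0\Gamma(\G^n)\cong\Z[\eta,\rho]/\big(\eta(2+\eta\rho),\rho(2+\eta\rho)\big).
\]
\end{thm}
\begin{proof}
Let $\cA_0$ be the additive category whose objects are the formal finite sums of the $\G^n$ and whose morphisms are the matrices with entries in the subring generated by $\eta$ and $\rho$. This subring contains $\epsilon$, so the faithful functor $\cA_0\to\mathrm{h}\cC$ is symmetric monoidal. Hence $\cA:=\cA_0\times_{\mathrm{h}\cC}\cC$ is an additive symmetric monoidal $\infty$-category. The morphisms of $\Lambda$ are generated by addition, the diagonal, negation, the zero maps, and permutations. By \eqref{eps}, the universal circle lifts to $\cA$.

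Let $\cD$ be the tensor category of additive presheaves of spectra on $\cA$. By Theorem \ref{universal}, the induced tensor functor $\cD\to\cC$ has a section that fixes the $\G^n$. Hence $\hom_\cD(\unit,\G^n)\to\Gamma(\G^n)$ has a section. Its source is connective with $\pi_0=\Hom_{\cA_0}(\unit,\G^n)$. Thus $\Gamma(\G^n)$ is connective, and $\eta$ and $\rho$ generate the ring.

The ring on the right-hand side is spanned by $1$, $\eta\rho$, and the powers $\eta^n$ and $\rho^n$ for $n>0$. For the circle $\unit[\Z/2]$ in $\rD(\Z)$, we have $\eta=-2$ and $\rho=1$. Hence $\eta^n$, $\rho^n$, and $\eta\rho$ have infinite order. For the topological circle in $\rD(\Z)$, we have $\eta\rho=0$. Hence $1$ and $\eta\rho$ are independent, and there are no further relations.
\end{proof}

\begin{thm}
\label{periodic}
There are symmetric monoidal equivalences $\cC[\rho^{-1}]\simeq\Sp\simeq\cC[\eta^{-1}]$.
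\end{thm}
\begin{proof}
Using $\D$, we only need to treat $\rho$. Since $\Sp$ is the initial tensor category, we must show that the space of circles $H$ in $\cD$ with invertible $\rho$ is contractible. One such circle is $\unit[\Z/2]$.

For any such $H$, the multiplication of the augmentation ideal $\ol H^\vee$ of $H(\Z)^\vee$ is an isomorphism. Since $\ol H^\vee$ is invertible, this ideal is freely generated by an idempotent. Hence $H(\Z)^\vee\simeq\unit\times\unit$ as commutative algebras, and $\pt(H)$ is the discrete set of idempotents of $R:=[\unit,\unit]$. Its group structure comes from the $R$-group scheme $\Spec(R\times R)$, which must be $\Z/2$. By \eqref{points}, the space $\Hom(\unit[\Z/2],H)$ is the same discrete set. The morphism given by an idempotent $e$ is multiplication by $e$ on the reduced parts. Hence exactly one of these morphisms is an isomorphism.
\end{proof}

\section{Snaith K-theory}

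In this section, we show that K-theory is Cartier dual to Betti realization.

We have $\P^\infty\simeq\rB\G_m$ by \cite[Theorem 3.1.29]{Arndt}, see also \cite[Remark 2.24]{Park}. Under this isomorphism, $\P^1\simeq\Sigma\G_m$ is the $1$-skeleton of the bar construction. Let $\beta\colon T\to\Sigma^\infty\rB\G_{m+}$ be the resulting map. The telescope $\KGL:=\Sigma^\infty\rB\G_{m+}[\beta^{-1}]$ is the localization at $\beta$ in $\CAlg(\cC)$, see \cite[Lemma 12.1]{BH}.

For a circle $H$, let
\[
\rB H(N):=\lvert H(N^\bullet)\rvert
\]
be the geometric realization of $H$ applied to the bar construction of $N$. This is again a symmetric monoidal functor. If $F$ classifies $H$, then $F(\Sigma^\infty\P^\infty_+)\simeq\rB H(\Z)$.

\begin{thm}
\label{snaith}
We have $\Mod_\KGL(\cC)\simeq\Sp$, and the functor $\KGL\otimes-$ corresponds to $b\D$. Hence $\D(\KGL)\simeq b_*\Sph$ as commutative algebras. For affine $X\in\Sm/\F_1$, there is a natural isomorphism of $\E_\infty$-rings
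\[
\Kth^\Sna(X)\simeq\Sph[\rB\cO^\times(X)].
\]
\end{thm}
\begin{proof}
Let $F\colon\cC\to\cD$ classify $H$. The algebra $\rB H(\Z)$ is the pushout $\unit\otimes_{H(\Z)}\unit$ in $\CAlg(\cD)$. Together with \eqref{points}, we obtain
\[
\Hom_{\CAlg}(\rB H(\Z),\unit)\simeq\Omega\Hom_{\CAlg}(H(\Z),\unit)\simeq\Omega\,\pt(H^\vee)\simeq\Hom(\unit[\Sigma\Z],H^\vee).
\]
A loop in $\Hom_\CAlg(H(\Z),\unit)$ gives a loop in $\Hom(\ol H,\unit)$, i.e., a map $\Sigma\ol H\to\unit$. On the left-hand side, this is the restriction along $\beta$. On the right-hand side, its adjoint $\Sigma\unit\to\ol H^\vee$ is the map of reduced parts. Hence the algebra maps $F(\KGL)\to\unit$ correspond to the isomorphisms $\unit[\Sigma\Z]\simeq H^\vee$.

It follows that a tensor functor $\Mod_\KGL(\cC)\to\cD$ is a circle $H$ with an isomorphism $H\simeq\unit[\Sigma\Z]^\vee$. These form a contractible space. Thus $\Mod_\KGL(\cC)$ is the initial tensor category $\Sp$, and $\KGL\otimes-$ classifies the dual of the topological circle, as does $b\D$. Pass to right adjoints to obtain $\KGL\simeq\D b_*\Sph$.

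Finally, $b\D$ sends the torus $N$ to the coalgebra $\Sph[\rB N^\vee]^\vee$. Hence $\Kth^\Sna(N)\simeq\Sph[\rB N^\vee]$, and $N^\vee$ is the group of units of the torus. The affine case follows by $\A^1$-invariance.
\end{proof}

\begin{rmk}
By the Barratt--Priddy--Quillen theorem, $\Sph[\rB\cO^\times(X)]$ is the group completion of the groupoid of finite free $\cO(X)$-sets. Hence $\Kth^\Sna$ is the Zariski sheafification of the K-theory of vector bundles on monoid schemes, cf.\ \cite{CLS}. This explains the discrepancy for $\P^1$ observed in \cite[Remark 2.24]{Park}.
\end{rmk}

\section{Circles and formal groups}

The purpose of this section is to prove a version of Quillen's theorem over $\F_1$.

An \emph{orientation} of an associative algebra $E\in\cC$ is a map $x\colon\Sigma^\infty\P^\infty\to T\otimes E$ that restricts to the unit on $\Sigma^\infty\P^1=T$. We set $E^n(X):=[\Sigma^\infty X_+,T^n\otimes E]$. We include the standard proof of the next result because we need it for noncommutative $E$.

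\begin{lem}
\label{pbf}
Let $E$ be an oriented associative algebra.
\begin{enumerate}
\item[\textup{(1)}] The element $\eta$ vanishes in $E$, and the symmetry of $T\otimes T$ induces the identity of $E\otimes T\otimes T$. Hence the classes in the graded ring $E^*(X)$ that factor through the unit of $E$ are central.
\item[\textup{(2)}] The class $x^n\in E^n(\P^n)$ is the composite of the projection to $\Sigma^\infty\P^n/\P^{n-1}$, an isomorphism with $T^n$, and the unit. Hence $1,x,\ldots,x^n$ induce an isomorphism of left $E$-modules
\[
E\otimes\Sigma^\infty\P^n_+\simeq\bigoplus_{i=0}^nE\otimes T^i,
\]
and $x^{n+1}=0$ on $\P^n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) In the skeleton filtration of $\Sigma^\infty\rB\G_m$, the layer $\Sigma^2\G^2$ is attached to $\Sigma\G$ by $d_0-d_1+d_2=-\eta$. Hence $\beta\eta=0$, so $\eta$ vanishes in $E$. The symmetry of $T\otimes T$ is $-\epsilon=1+\eta\rho$ by \eqref{eps}.

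(2) Let $U_0,\ldots,U_n$ be the standard charts, with $U_n=\P^n-\P^{n-1}$. The union $U:=U_0\cup\cdots\cup U_{n-1}$ is a line bundle over $\P^{n-1}$, so
\[
\P^n/\P^{n-1}\simeq\P^n/U\simeq U_n/(U_n\cap U)\simeq(\A^1/\G_m)^{\wedge n}.
\]
The tautological torsor is trivial on $U_i$, so $x$ lifts to a class $y_i$ on $\P^n/U_i$. Then $x^n$ is the image of the class $y_0\cdots y_{n-1}$ on $\P^n/U$. The restriction of $y_i$ to $U_n/(U_n\cap U_i)\simeq\A^1/\G_m$ can be computed on the closure of the $i$th coordinate axis. This closure is a line, so the restriction is the unit up to an isomorphism $\Sigma^\infty\A^1/\G_m\simeq T$. This proves the first claim, and the others follow by induction on $n$.
\end{proof}

\begin{const}
\label{algebras}
We set $V:=T^{-1}\otimes\Sigma^\infty\P^\infty$, with the map $\unit\to V$ given by $\P^1$. The cofiber $V/\unit$ has an exhaustive increasing filtration with layers $T^n$ for $n\geq1$.

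Let $M_1$ and $M_\infty$ be the free associative and the free commutative algebra on the pointed object $\unit\to V$. Both are oriented; $M_1$ is the analog of the spectrum $M\xi$ of \cite{BR}. They have compatible word length filtrations with layers $(V/\unit)^{\otimes k}$ and $((V/\unit)^{\otimes k})_{h\Sigma_k}$ for $k\geq0$. Let $Q$ be obtained from the free commutative algebra on $T$ by inverting the generator, so that
\begin{equation}
\label{Q}
Q\simeq\bigoplus_{m\in\Z}\colim_k\,(T^{\otimes k})_{h\Sigma_k}\otimes T^{m-k}.
\end{equation}
We set $P:=M_\infty\otimes Q$.

A \emph{coordinate} on a circle $H$ is a map $\ol{\rB H}\to\unit$ whose restriction to $\Sigma\ol H$ is an isomorphism. Suppose that $F$ classifies $H$. An algebra map $F(P)\to\unit$ is a pair of a unital map $F(V)\to\unit$ and an isomorphism $F(T)\to\unit$. Taking their tensor product identifies such pairs with the coordinates on $H$.
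\end{const}

Let $A$ be an $\E_\infty$-ring. Recall from \cite[\S\S 1.2, 1.6]{Ell} that a coalgebra over $A$ is \emph{smooth of dimension $r$} if it is flat and its $\pi_0$ is the divided power coalgebra on a projective module of rank $r$. A (one-dimensional) \emph{formal group} over $A$ is an object $C\in\Ab(\cCAlg(\Mod_A))$ such that $C(\Z)$ is smooth of dimension $1$. A \emph{coordinate} on $C$ is a map $x\colon\ol C\to A$ with $\pi_0C(\Z)^\vee=(\pi_0A)[[x]]$. Coordinates exist Zariski locally on $\pi_0A$.

\begin{prop}
\label{koszul}
The functor $\rB$ is an equivalence from the space of circles in $\Mod_A$ admitting a coordinate to the space of formal groups over $A$ admitting a coordinate. The coordinates on $H$ are the coordinates on $\rB H$.
\end{prop}
\begin{proof}
Let $H$ be classified by $F$, with a coordinate $x$. By Lemma \ref{pbf} for $F_*A$, the $A$-module $\rB H(\Z)$ is free on a basis dual to the powers of $x$. Hence $\rB H$ is a formal group with coordinate $x$. A series $\sum_{i\geq1}a_ix^i$ is a coordinate in either sense if and only if $a_1$ is a unit.

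To construct an inverse, set $\cX:=\CAlg(\Mod_A)^{\mathrm{op}}$. By \cite[Theorem 1.3.15]{Ell}, duality identifies the maps of smooth coalgebras with the continuous maps of their dual algebras. An augmented map is automatically continuous. Hence pointed smooth coalgebras form a full subcategory of $\cX_*$. The \v{C}ech nerve of the base point defines a functor $\Omega\colon\cX_*\to\Grp(\cX)$, whose left adjoint is geometric realization.

Let $C$ be a formal group admitting a coordinate, and set $O:=C(\Z^r)^\vee$, so that $\pi_*O=(\pi_*A)[[t_1,\ldots,t_r]]$. The counit at $O$ is the map
\begin{equation}
\label{counit}
O\to\Tot(A^{\otimes_O(\bullet+1)}).
\end{equation}
The $O$-module $A$ is the Koszul complex on $t_1,\ldots,t_r$ and hence is dualizable. By \cite[Proposition 2.21]{MNN}, the target of \eqref{counit} is the $(t_1,\ldots,t_r)$-adic completion of $O$. Thus \eqref{counit} is an isomorphism, and $\Omega$ is fully faithful on such objects. It also sends their products as coalgebras to products, since $O\otimes_AO'\to O\widehat\otimes_AO'$ is an isomorphism modulo the coordinates. We obtain a fully faithful functor from formal groups admitting a coordinate to
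\[
\Ab(\Grp(\cX))\simeq\Ab(\cX),
\]
where the equivalence holds because $\Ab(\cX)$ is additive.

Now take $r=1$, and let $I$ be the augmentation ideal of $O$. The reduced part of $A\otimes_OA$ is $\Sigma I\otimes_OA\simeq\Sigma A$, which is invertible. After dualizing, $\Omega C$ is therefore a circle. Under \eqref{counit}, restriction to the $1$-skeleton is the canonical map $I\to I\otimes_OA$. Hence $t_1$ is a coordinate on $\Omega C$.

It remains to show that the unit $H\to\Omega\rB H$ is an isomorphism when $H$ has a coordinate $x$. On the duals of the suspended reduced parts, it is a map $I\otimes_OA\to(\Sigma\ol H)^\vee$ of free $A$-modules of rank $1$. By the triangle identity, it sends the generator $x$ to the restriction of $x$ to $\Sigma\ol H$, which is a generator.
\end{proof}

\begin{thm}
\label{quillen}
For $k\geq0$, set $R^k:=\Gamma(P^{\otimes k+1})$. Then $\Mod_{P^{\otimes k+1}}(\cC)\simeq\Mod_{R^k}$. The $\E_\infty$-ring $R^k$ is connective, and it classifies formal groups with $k+1$ coordinates. In particular, $\pi_0R^0$ is the Lazard ring, and
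\[
\QCoh(\Msp)\simeq\Tot\Mod_{R^\bullet},\qquad\QCoh(\Mfg)\simeq\Tot\rD(\pi_0R^\bullet).
\]
Under these equivalences, the image of $T$ is $\omega^{-1}$.
\end{thm}
\begin{proof}
We have $T\otimes P\simeq P$. By Theorem \ref{universal}, the unit is a compact generator of $\Mod_{P^{\otimes k+1}}(\cC)$, so the first claim follows from \cite[Proposition 7.1.2.7]{HA}. Hence $\Hom_\CAlg(R^k,A)$ is the space of circles in $\Mod_A$ with $k+1$ coordinates. By Proposition \ref{koszul}, this is naturally the space of formal groups over $A$ with $k+1$ coordinates.

The latter space only involves flat modules, and base change identifies the flat modules over $\tau_{\geq0}A$ and $A$ \cite[Proposition 7.2.2.16]{HA}. Hence $\Hom(R^k,\tau_{\geq0}A)\simeq\Hom(R^k,A)$. Taking $A=R^k$, we see that $R^k$ is a retract of $\tau_{\geq0}R^k$, so it is connective.

Thus $\Spec(R^\bullet)$ is the \v{C}ech nerve of $\Spec(R^0)\to\Msp$, which is Zariski locally surjective. The same holds for $\pi_0R^\bullet$ and $\Mfg$ after restricting to discrete rings. Zariski descent gives the two equivalences. Finally, the dual of $T$ maps to $I\otimes_OA=\omega$.
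\end{proof}

\section{Chow t-structure}

In this section, we prove descent along $P$.

Let $\cC_{\geq0}$ be generated by the $T^n$ for $n\in\Z$ under colimits and extensions. This defines the \emph{Chow t-structure}. For objects of $\cC$, undecorated $\tau$ and $\pi_i$ refer to it. We have $E\in\cC_{\leq0}$ if and only if all $\Gamma(T^n\otimes E)$ are coconnective. The t-structure is right complete and compatible with filtered colimits and tensor products.

The algebra $P$ is connective, and $T\otimes P\simeq P$. Hence the forgetful functor $\Mod_{R^0}\simeq\Mod_P(\cC)\to\cC$ is t-exact, i.e.,
\begin{equation}
\label{Pexact}
\Gamma(\tau_{\geq n}E)\simeq\tau_{\geq n}\Gamma(E)\quad\text{for every $P$-module $E$.}
\end{equation}

An object $E$ is \emph{flat} if $E\otimes-$ is t-exact. Flat objects include the $T^n$, and they are closed under extensions, tensor products, and filtered colimits. Hence $M_1$ and $M_1/\unit$ are flat. It follows that $E\to M_1\otimes E$ is a monomorphism for $E$ in the heart, and that $M_1\otimes-$ is conservative on bounded above objects.

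\begin{lem}
\label{exact}
The functor $\Gamma(M_1\otimes-)\colon\cC\to\Sp$ is t-exact.
\end{lem}
\begin{proof}
It is left t-exact since $M_1$ is flat. We need to show that $\Gamma(M_1\otimes T^m)$ is connective for all $m\in\Z$. By Theorem \ref{morel}, $\Gamma(T^n)$ is $n$-connective. The word length filtrations then show that $\Gamma(M_1\otimes T^m)$ and $X:=\Gamma(M_\infty\otimes T^m)$ are $m$-connective.

We first show that $X$ is connective. By \eqref{Q}, the spectrum $\colim_kX_{h\Sigma_k}$ is a summand of $R^0$, so it is connective. The group $\Sigma_k$ acts trivially on $\pi_*X$ by Lemma \ref{pbf}(1). Hence the lowest nonzero homotopy group of $X$ maps isomorphically to that of the colimit, which proves the claim.

We now use descending induction on $m$, the case $m\geq0$ being clear. We set $G:=\Gamma(M_1\otimes T^m\otimes-)$. By the previous paragraph, $G(M_\infty)$ is connective. By induction, $G((V/\unit)^{\otimes k})$ is connective for $k\geq1$. A connective spectrum surjects onto its homotopy orbits on $\pi_0$. Comparing the word length filtrations, we see that
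\[
G(M_1/\unit)\to G(M_\infty/\unit)
\]
is a map of connective spectra that is surjective on $\pi_0$. The boundary map $G(M_1/\unit)\to\Sigma G(\unit)$ is zero, since the multiplication splits $M_1\to M_1\otimes M_1$. Hence $\pi_0G(M_\infty/\unit)\to\pi_{-1}G(\unit)$ is zero. The long exact sequence of $G(\unit)\to G(M_\infty)\to G(M_\infty/\unit)$ shows that $G(\unit)$ is connective.
\end{proof}

The next lemma replaces the Chern classes on Grassmannians. Let $E$ be an oriented associative algebra, and consider the graded ring
\[
S:=\lim_NE^*((\P^N)^k),
\]
where the limit is taken in each degree. By Lemma \ref{pbf}, its homogeneous elements are uniquely written as formal sums $\sum c_\alpha x^\alpha$, where $c_\alpha\in E^*:=E^*(\P^0)$ and $x^\alpha:=x_1^{\alpha_1}\cdots x_k^{\alpha_k}$. The $x_i$ need not commute with each other or with $E^*$. The group $\Sigma_k$ acts on $S$ by ring automorphisms.

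\begin{lem}
\label{schur}
Let $f\in\Z[x_1,\ldots,x_k]$ be symmetric and homogeneous of degree $n$. Then there is a $\Sigma_k$-invariant element of $S$ of degree $n$ that equals $f$ up to terms with $\lvert\alpha\rvert>n$.
\end{lem}
\begin{proof}
Let $J\subset E^*((\P^N)^k)$ be the two-sided ideal generated by the $x_i$. Its elements vanish on each of the finitely many standard charts, so $J$ is nilpotent. By Lemma \ref{pbf}(1), $x_i$ becomes central when the $i$th factor is restricted to $\P^1$. Hence any commutator with $x_i$ only has terms with $\alpha_i\geq2$, so it lies in $J^2$. It follows that $J^d/J^{d+1}$ is spanned over $E^*$ by the $x^\alpha$ with $\lvert\alpha\rvert=d$. By nilpotence, $J^d$ is spanned by those with $\lvert\alpha\rvert\geq d$. Passing to the limit, the filtration of $S$ by $\lvert\alpha\rvert$ is complete and multiplicative. Its associated graded ring is $E^*[x_1,\ldots,x_k]$ with central variables.

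Let $K\subset S$ be the ideal of elements that vanish on all the diagonals on which two factors agree. For a monomial $g$, the element
\[
a(g):=\sum_{w\in\Sigma_k}\mathrm{sgn}(w)\,w(g)
\]
lies in $K$, since each diagonal is fixed pointwise by a transposition. The leading form of $\delta:=a(x_1^{k-1}x_2^{k-2}\cdots x_k^0)$ is $\Delta:=\prod_{i<j}(x_i-x_j)$, which is a nonzero divisor. The leading form of an element of $K$ vanishes under each substitution $x_i=x_j$, so it is divisible by $\Delta$. By successive approximation, every element of $K$ is $s\delta$ for a unique $s\in S$.

Write $a(g)=s\delta$. Both $a(g)$ and $\delta$ transform by the sign character, so uniqueness shows that $s$ is invariant. If the exponents of $g$ are strictly decreasing, then the leading form of $s$ is a Schur polynomial by Jacobi's formula. To conclude, observe that the Schur polynomials span the integral symmetric polynomials.
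\end{proof}

We set $\unit_0:=\pi_0\unit$ and $P_0:=\pi_0P$, which are commutative algebras. The heart of $\Mod_{\unit_0}(\cC)$ is the heart of $\cC$. A $\unit_0$-module $E$ is \emph{flat} if $E\otimes_{\unit_0}-$ is t-exact. For example, $T^n_0:=T^n\otimes\unit_0$ is flat.

\begin{prop}
\label{flat}
The $\unit_0$-module $P_0$ and the cofiber of $\unit_0\to P_0$ are flat.
\end{prop}
\begin{proof}
The functor $\pi_0$ from $\cC_{\geq0}$ to the heart is symmetric monoidal and preserves colimits. We compute tensor products and symmetric powers in the heart. The symmetry of $T_0\otimes T_0$ is trivial by Lemma \ref{pbf}(1), since $\unit_0\to M_1\otimes\unit_0$ is a monomorphism. With $W_N:=\pi_0\Sigma^\infty\P^N$, we obtain
\[
\pi_0Q\cong\bigoplus_{m\in\Z}T^m_0,\qquad\pi_0M_\infty\cong\colim_{k,N}T^{-k}\otimes\Sym^kW_N.
\]
Note that $W_0=0$ and $W_i/W_{i-1}\cong T^i_0$.

Fix $k,N\geq1$. Let $Y_n\subset\Sym^kW_N$ be the sum of the images of $W_{\alpha_1}\otimes\cdots\otimes W_{\alpha_k}$ for $\lvert\alpha\rvert\leq n$. By right exactness, there is an epimorphism
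\begin{equation}
\label{epi}
\bigoplus_\lambda T^n_0\to Y_n/Y_{n-1},
\end{equation}
where $\lambda$ runs over the sequences $N\geq\lambda_1\geq\cdots\geq\lambda_k\geq1$ with $\lvert\lambda\rvert=n$.

For such a sequence $\mu$, apply Lemma \ref{schur} to $E=M_1$ and the monomial symmetric polynomial of $\mu$. The resulting invariant class gives a map
\[
s_\mu\colon\Sym^kW_N\to M_1\otimes T^n_0.
\]
On $\P^{\alpha_1}\times\cdots\times\P^{\alpha_k}$, this class vanishes if $\lvert\alpha\rvert<n$. For $\alpha=\lambda$, it is $x^\lambda$ if $\lambda=\mu$ and $0$ otherwise. Hence $s_\mu$ kills $Y_{n-1}$. By Lemma \ref{pbf}(2), the composite of \eqref{epi} with $(s_\mu)_\mu$ is, up to isomorphism, a sum of the monomorphisms $T^n_0\to M_1\otimes T^n_0$. Thus \eqref{epi} is an isomorphism.

It follows that $\Sym^kW_N$ and its quotient by $Y_k\cong T^k_0$ are finite extensions of flat modules. The unit of $\pi_0M_\infty$ is induced by the inclusion of $Y_k$. Pass to the colimit and tensor with $\pi_0Q$ to conclude.
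\end{proof}

\begin{thm}
\label{heart}
There is a t-exact tensor functor $\Mod_{\unit_0}(\cC)\to\QCoh(\Mfg)$ that sends $T_0$ to $\omega^{-1}$ and is an equivalence on bounded above objects.
\end{thm}
\begin{proof}
By Proposition \ref{flat}, the tensor power $P_0^k$ of $k+1$ copies of $P_0$ over $\unit_0$ lies in the heart, so it is $\pi_0(P^{\otimes k+1})$. Theorem \ref{quillen} and \eqref{Pexact} give t-exact equivalences $\Mod_{P^k_0}(\cC)\simeq\rD(\pi_0R^k)$. Hence base change defines the functor
\[
\Mod_{\unit_0}(\cC)\to\Tot\Mod_{P_0^\bullet}(\cC)\simeq\QCoh(\Mfg).
\]
By Proposition \ref{flat} again, $P_0\otimes_{\unit_0}-$ is t-exact and is faithful on the heart. Hence it is conservative on coconnective modules. It preserves totalizations of coconnective modules, since each homotopy object of such a totalization is computed at a finite stage. The descent criterion \cite[Corollary 4.7.5.3]{HA} finishes the proof.
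\end{proof}

The next result is not needed in the following sections.

\begin{thm}
\label{completion}
The Postnikov completion $\widehat\cC_{\geq0}:=\lim_n\tau_{\leq n}\cC_{\geq0}$ is equivalent to the $\infty$-category of connective objects of $\QCoh(\Msp)$. Moreover, $\lim_n\tau_{\leq n}\unit\simeq\unit^\wedge_\eta$. Hence
\[
\hom(T^q,\unit^\wedge_\eta)\simeq\Gamma(\Msp,\omega^q).
\]
\end{thm}
\begin{proof}
The $P^{\otimes k+1}$-modules in $\widehat\cC_{\geq0}$ are the connective $R^k$-modules, because the latter are Postnikov complete. By Theorem \ref{quillen}, the first claim says that modules in $\widehat\cC_{\geq0}$ descend along $\unit\to P$. Maps of universal descent are closed under composition, and if a composite $A\to B\to B'$ is of universal descent, then so is $A\to B$ \cite[Lemma 3.1.2]{LZ}. Hence it suffices to treat the base changes of $\unit\to\unit_0$ and $\unit_0\to P_0$. For the second map, the proof of Theorem \ref{heart} applies to $n$-truncated modules, and we pass to the limit.

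A base change $A\to B$ of the first map has a $1$-connective fiber $I$. In this paragraph, tensor products are over $A$. For a connective module $E$, the fiber of $E\to\Tot_k(B^{\otimes\bullet+1}\otimes E)$ is $I^{\otimes k+1}\otimes E$ \cite[Proposition 2.14]{MNN}. Hence $E$ is the totalization. Conversely, let $E^\bullet$ be a connective descent datum. Then $B\otimes E^\bullet\simeq B^{\otimes\bullet+1}\otimes E^0$, so the fiber of $\Tot_kE^\bullet\to\Tot_{k-1}E^\bullet$ becomes $k$-connective after tensoring with $B$. This fiber is bounded below and $\pi_0A\cong\pi_0B$, so it is itself $k$-connective. Thus $\Tot E^\bullet$ is connective and $B\otimes\Tot E^\bullet\simeq E^0$. This proves the first claim.

Bounded above objects are $\eta$-complete, since $\G^j\otimes\cC_{\leq n}\subset\cC_{\leq n-j}$. The cofiber $W$ of $\eta\colon\G\to\unit$ is flat and dualizable. For the second claim, it therefore suffices to show $W\simeq\lim_n\tau_{\leq n}W$. Let $I$ now be the fiber of $\unit\to M_1$, and set $E^\wedge:=\lim_kE/(I^{\otimes k}\otimes E)$. Since $\Sigma I$ is flat, $E\simeq E^\wedge$ for bounded above $E$. By Lemma \ref{exact}, we have $\lim_nM_1\otimes I^{\otimes j}\otimes\tau_{>n}W\simeq0$ for every $j$. Hence
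\[
W^\wedge\simeq\lim_n(\tau_{\leq n}W)^\wedge\simeq\lim_n\tau_{\leq n}W.
\]

It remains to show $\lim_kI^{\otimes k}\otimes W\simeq0$. Consider the t-structure $h$ generated by the $\G^n$. By Theorem \ref{morel}, the functors $\Gamma(\G^n\otimes-)$ are t-exact for $h$. The objects $I$ and $W$ are $h$-connective. The algebra $M_1$ is obtained from $\unit$ by attaching one cell $T$ and then cells $T^n$ with $n\geq2$. The first attaching map lies in $\pi_{1,1}\unit=\Z\eta$, and $\eta$ vanishes in $M_1$. Hence $\pi^h_0M_1\cong(\pi^h_0\unit)/\eta$. Each $\pi^h_iW$ is an extension of two objects killed by $\eta$, which are therefore $M_1$-modules. For an $M_1$-module $E$, the map $I\otimes E\to E$ is zero. Thus the tower $I^{\otimes k}\otimes\tau^h_{\leq n}W$ is pro-zero for every $n$. Since $I^{\otimes k}\otimes\tau^h_{>n}W$ is $(n+1)$-connective for $h$, all the towers $\pi_{p,q}(I^{\otimes k}\otimes W)$ are pro-zero.
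\end{proof}

\section{Motivic spectral sequence}

In this section, we apply Cartier duality to the previous results, and we compare them with the motivic cohomology of $\Z$.

Since $\D(T^{-q})\simeq\unit(q)$, the involution $\D$ takes the Chow t-structure to the motivic t-structure and $\unit_0$ to $\MZ$. We set $\DM(\F_1):=\Mod_{\MZ}(\cC)$.

\begin{thm}
\label{mixed}
There is a t-exact tensor functor $\DM(\F_1)\to\QCoh(\Mfg)$ that sends $\MZ(q)$ to $\omega^q$ and is an equivalence on bounded above objects. In particular, it identifies the hearts, and
\[
H^p(\F_1,\Z(q))\cong H^p(\Mfg,\omega^q)\cong\Ext^{p,2q}_{\MU_*\MU}(\MU_*,\MU_*).
\]
\end{thm}
\begin{proof}
Apply $\D$ to Theorem \ref{heart}. The comparison of $\Mfg$ with $(\MU_*,\MU_*\MU)$ is the theorem of Quillen, Landweber, and Novikov, see \cite[\S 4.1]{Ravenel}.
\end{proof}

\begin{thm}
\label{ahss}
The unit induces $\MZ\simeq\pi^\mot_0\KGL$, and for $n\in\Z$ we have
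\[
\pi^\mot_{2n}\KGL\simeq\MZ(n),\qquad\pi^\mot_{2n+1}\KGL\simeq0.
\]
There is an isomorphism of filtered $\E_\infty$-rings $\Gamma(\tau^\mot_{\geq2\bullet}\KGL)\simeq\Fil^\bullet_\AN\Sph$.
\end{thm}
\begin{proof}
By Theorem \ref{snaith}, we may prove the corresponding claims for $b_*\Sph$ and the Chow t-structure. Let $\MUP$ be periodic complex bordism. It can replace $\MU$ in the definition of $\Fil^\bullet_\AN\Sph$ \cite{HRW}, and $\Tot\MUP^{\otimes\bullet+1}\simeq\Sph$. The filtration is complete, with graded pieces $\Sigma^{2w}R\Gamma(\Mfg,\omega^w)$. The normalized cobar complex shows that $H^s(\Mfg,\omega^w)=0$ for $s>w$. Hence $\Fil^w_\AN\Sph$ is $w$-connective for all $w\in\Z$.

We set $E^\bullet:=b_*(\MUP^{\otimes\bullet+1})$, so that $\Tot E^\bullet\simeq b_*\Sph$ and $T\otimes E^\bullet\simeq\Sigma^2E^\bullet$. The complex orientation of $\MUP$ is a coordinate on the topological circle, so it gives a map of cosimplicial algebras $P^{\otimes\bullet+1}\to E^\bullet$. By Theorem \ref{quillen} and Quillen's theorem, this map is an isomorphism on $\pi_0\Gamma$. Using \eqref{Pexact}, we obtain
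\[
\pi_{2n}E^\bullet\simeq T^{-n}\otimes P^\bullet_0,\qquad\pi_{2n+1}E^\bullet\simeq0,
\]
with $P_0^\bullet$ as in the proof of Theorem \ref{heart}. Consider the filtered commutative algebra $F^n:=\Tot\tau_{\geq2n}E^\bullet$. By Theorem \ref{heart} and \eqref{Pexact},
\[
F^n/F^{n+1}\simeq\Sigma^{2n}T^{-n}_0,\qquad\Gamma(T^m\otimes F^n)\simeq\Sigma^{2m}\Fil^{n-m}_\AN\Sph.
\]
It remains to show $F^n\simeq\tau_{\geq2n}b_*\Sph$. The cofiber of $F^n\to b_*\Sph$ is $\Tot\tau_{<2n}E^\bullet$, which lies in $\cC_{<2n}$. Hence we only need to show $F^n\in\cC_{\geq2n}$.

The spectrum $\Gamma(T^m\otimes F^{n'})$ is $(m+n')$-connective. Since $M_1$ is built from the $T^j$ with $j\geq0$, so is $\Gamma(M_1\otimes T^m\otimes F^{n'})$. For $n'\geq n$, the spectrum $\Gamma(M_1\otimes T^m\otimes F^n/F^{n'})$ is $2n$-connective by Lemma \ref{exact}. Taking $n'$ large, we see that $\Gamma(M_1\otimes T^m\otimes F^n)$ is $2n$-connective for every $m$. By Lemma \ref{exact} again, $M_1\otimes\tau_{<2n}F^n\simeq0$, and hence $\tau_{<2n}F^n\simeq0$.
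\end{proof}

Let $f^*\colon\cC\to\SH(\Z)$ be the base change functor, which classifies the circle $\G_{m,\Z}$. Its right adjoint $f_*$ preserves colimits, since $f^*$ preserves compact objects. We have $f^*\KGL\simeq\KGL_\Z$ by \cite{GS} and \cite{SO}. Let $\Fil^\bullet\KGL_\Z$ be the slice filtration, which is exhaustive and multiplicative. By \cite{Bslice}, its graded pieces are $\Sigma^{2n}\MZ_\Z(n)$, where $\MZ_\Z$ is the spectrum of \cite{Spitzweck} representing the Bloch--Levine motivic cohomology. Its global sections are the motivic filtration $\Fil^\bullet_\mot\Kth(\Z)$.

\begin{thm}
\label{basechange}
The map $\KGL\to f_*\KGL_\Z$ has a unique lift, up to contractible choice, to a morphism of filtered commutative algebras
\[
\tau^\mot_{\geq2\bullet}\KGL\to f_*\Fil^\bullet\KGL_\Z.
\]
It induces a morphism of filtered $\E_\infty$-rings $\Fil^\bullet_\AN\Sph\to\Fil^\bullet_\mot\Kth(\Z)$ and a tensor functor $\DM(\F_1)\to\Mod_{\MZ_\Z}(\SH(\Z))$ sending $\MZ(q)$ to $\MZ_\Z(q)$.
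\end{thm}
\begin{proof}
We use the known vanishing $H^p(\Z,\Z(q))=0$ for $p<0$. Indeed, by the localization sequence, it suffices to check it for prime fields $k$. Their motivic cohomology with finite coefficients vanishes in negative degrees by the theorems of Rost--Voevodsky and Geisser--Levine. Hence $H^p(k,\Z(q))$ embeds into the weight $q$ part of $\Kth_{2q-p}(k)_\Q$ for $p<0$, which vanishes by the computations of Borel and Quillen. See \cite[Chapter VI]{Weibel} for these results.

The vanishing says that $f_*\MZ_\Z$ is coconnective for the motivic t-structure. The object $f_*(\KGL_\Z/\Fil^n\KGL_\Z)$ is a filtered colimit of extensions of the $\Sigma^{2m}f_*\MZ_\Z(m)$ with $m<n$, so it is $(2n-2)$-truncated. Hence
\begin{equation}
\label{cover}
\tau^\mot_{\geq2n}f_*\Fil^n\KGL_\Z\simeq\tau^\mot_{\geq2n}f_*\KGL_\Z.
\end{equation}
The filtered objects $E^\bullet$ with $2n$-connective $E^n$ form a symmetric monoidal subcategory, and its inclusion has the right adjoint $E^n\mapsto\tau^\mot_{\geq2n}E^n$. This adjunction passes to commutative algebras, so \eqref{cover} proves the first claim. Take global sections and use Theorem \ref{ahss} to obtain the morphism of filtered $\E_\infty$-rings. On the $0$th graded pieces, we obtain an algebra map $f^*\MZ\to\MZ_\Z$, which gives the tensor functor.
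\end{proof}

\section{Logarithmic motives over \texorpdfstring{$\F_1$}{F1}}

In this section, we compare $\SH(\F_1)$ with $\logSH(\F_1)$.

Recall from \cite[Definition 2.9]{Park} that $\logSH_{S^1}(\F_1)$ consists of the Zariski sheaves of spectra on $\SmlSm/\F_1$ that are invariant under $\square:=(\P^1,\infty)$ and under dividing covers. Inverting $\P^1$ gives $\logSH(\F_1)$. The assignment $X\mapsto X-\partial X$ induces a tensor functor $\omega_\sharp$ to $\SH_{S^1}(\F_1)$, and similarly after inverting $\P^1$. We write $\omega^*$ for its right adjoint; this notation is unrelated to the line bundle $\omega$. On $S^1$-spectra, we have $\omega^*E(X)=E(X-\partial X)$, and $\omega^*$ is fully faithful by \cite[Theorem 2.23]{Park}. We set $\Gmlog:=(\P^1,0+\infty)$.

\begin{thm}
\label{log}
The functor $\omega^*\colon\SH(\F_1)\to\logSH(\F_1)$ is a fully faithful tensor functor that sends $\G_m$ to $\Gmlog$. Hence
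\[
\Sigma^\infty(\rB\Gmlog)_+[\beta^{-1}]\simeq\omega^*\KGL,
\]
and this spectrum represents $X\mapsto\Kth^\Sna(X-\partial X)$. Moreover, $\P^1$ is not a symmetric object of $\logSH_{S^1}(\F_1)$.
\end{thm}
\begin{proof}
We first work with $S^1$-spectra. As in Proposition \ref{tori}, Zariski sheaves on $\SmlSm/\F_1$ are presheaves on the affine objects, with the objectwise tensor product. In these terms, $\omega^*$ is restriction along $U\mapsto u(U-\partial U)\in\Lambda$. Restriction preserves colimits and tensor products, and here its values are already local. Hence $\omega^*$ is a tensor functor.

It sends $\G_m$ to the sheaf of groups $\mathcal G(X):=\cO^\times(X-\partial X)$. The map $\Gmlog\to\mathcal G$ is injective by \cite[Propositions B.37, C.21]{Park}. A section of $\mathcal G(X)$ is a character $m$ that vanishes on the rays of $X-\partial X$. Subdividing the fan of $X$ along the hyperplane $m=0$ gives a dividing cover on which $m$ extends to a morphism to $\Gmlog$. By \cite[Proposition D.9]{Park}, it has a refinement in $\SmlSm/\F_1$. Dividing covers admit a calculus of right fractions \cite[Proposition 2.6]{Park}, so the localization of a presheaf at them is the filtered colimit over dividing covers. Hence $\Gmlog\to\mathcal G$ becomes an isomorphism. We use it to regard $\Gmlog$ as a group object.

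The square formed by $\Gmlog$, $(\P^1,0)$, $(\P^1,\infty)$, and $\P^1$ is cocartesian in Zariski sheaves, since two parallel arrows are isomorphisms over each standard chart. Its two middle terms are isomorphic to $\square$. Hence $\omega^*T\simeq T$, and $\logSH(\F_1)$ is the base change of $\logSH_{S^1}(\F_1)$ along $\SH_{S^1}(\F_1)\to\SH(\F_1)$.

Since $\omega_\sharp$ is symmetric monoidal and $\omega_\sharp\omega^*\simeq\id$, the adjunction $\omega_\sharp\dashv\omega^*$ satisfies the projection formula. It is therefore an adjunction of $\SH_{S^1}(\F_1)$-modules with invertible counit. Base change preserves such adjunctions, which proves the first claim. The claims on $\KGL$ follow from it. For the last claim, apply $\omega_\sharp$ and use Corollary \ref{notsym}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Arndt} P.~Arndt, \emph{Abstract motivic homotopy theory}, PhD thesis, Universit\"at Osnabr\"uck, 2017.
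\bibitem{Breal} T.~Bachmann, \emph{Motivic and real \'etale stable homotopy theory}, Compos. Math., 154 (2018).
\bibitem{Bslice} T.~Bachmann, \emph{The very effective covers of KO and KGL over Dedekind schemes}, arXiv:2201.02786.
\bibitem{BH} T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque, 425 (2021).
\bibitem{BKWX} T.~Bachmann, H.~J. Kong, G.~Wang, and Z.~Xu, \emph{The Chow t-structure on the $\infty$-category of motivic spectra}, Ann. of Math., 195 (2022).
\bibitem{BR} A.~Baker and B.~Richter, \emph{Quasisymmetric functions from a topological point of view}, Math. Scand., 103 (2008).
\bibitem{Chen} X.~Chen, \emph{Logarithmic Suslin rigidity and comparisons of logarithmic motives}, arXiv:2611.39983.
\bibitem{CLS} C.~Chu, O.~Lorscheid, and R.~Santhanam, \emph{Sheaves and K-theory for $\F_1$-schemes}, Adv. Math., 229 (2012).
\bibitem{Dugger} D.~Dugger, \emph{Coherence for invertible objects and multigraded homotopy rings}, Algebr. Geom. Topol., 14 (2014).
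\bibitem{DI} D.~Dugger and D.~C. Isaksen, \emph{Motivic Hopf elements and relations}, New York J. Math., 19 (2013).
\bibitem{GS} D.~Gepner and V.~Snaith, \emph{On the motivic spectra representing algebraic cobordism and algebraic K-theory}, Doc. Math., 14 (2009).
\bibitem{GWX} B.~Gheorghe, G.~Wang, and Z.~Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math., 226 (2021).
\bibitem{Greg} R.~Gregoric, \emph{Moduli stack of oriented formal groups and cellular motivic spectra over $\mathbf C$}, arXiv:2111.15212.
\bibitem{HRW} J.~Hahn, A.~Raksit, and D.~Wilson, \emph{A motivic filtration on the topological cyclic homology of commutative ring spectra}, arXiv:2206.11208.
\bibitem{Levine} M.~Levine, \emph{The Adams--Novikov spectral sequence and Voevodsky's slice tower}, Geom. Topol., 19 (2015).
\bibitem{LZ} Y.~Liu and W.~Zheng, \emph{Enhanced six operations and base change theorem for higher Artin stacks}, arXiv:1211.5948.
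\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem{Ell} J.~Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.
\bibitem{Manin} Yu.~Manin, \emph{Lectures on zeta functions and motives (according to Deninger and Kurokawa)}, Ast\'erisque, 228 (1995).
\bibitem{MNN} A.~Mathew, N.~Naumann, and J.~Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math., 305 (2017).
\bibitem{Morel} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem{Mou} T.~Moulinos, \emph{Filtered formal groups, Cartier duality, and derived algebraic geometry}, arXiv:2101.10262.
\bibitem{Park} D.~Park, \emph{Construction of logarithmic cohomology theories I}, arXiv:2503.01043.
\bibitem{Park2} D.~Park, \emph{Motivic spectra are logarithmic}, arXiv:2612.15717.
\bibitem{Pet} E.~C. Peterson, \emph{Coalgebraic formal curve spectra and the annular tower}, arXiv:1904.10849.
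\bibitem{Pst} P.~Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}, Invent. Math., 232 (2023).
\bibitem{Ravenel} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
\bibitem{Robalo} M.~Robalo, \emph{K-theory and the bridge from motives to noncommutative motives}, Adv. Math., 269 (2015).
\bibitem{Soule} C.~Soul\'e, \emph{Les vari\'et\'es sur le corps \`a un \'el\'ement}, Mosc. Math. J., 4 (2004).
\bibitem{Spitzweck} M.~Spitzweck, \emph{A commutative $\P^1$-spectrum representing motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr., 157 (2018).
\bibitem{SO} M.~Spitzweck and P.~A. {\O}stv{\ae}r, \emph{The Bott inverted infinite projective space is homotopy algebraic K-theory}, Bull. Lond. Math. Soc., 41 (2009).
\bibitem{TO} J.~Tate and F.~Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ec. Norm. Sup\'er., 3 (1970).
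\bibitem{Weibel} C.~A. Weibel, \emph{The K-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.
\end{thebibliography}
\end{document}
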